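\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\title[Arithmetic groups of large rank are not solitary]{Arithmetic groups of large rank are not absolutely profinitely solitary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40, 20E18}
\keywords{profinite rigidity, Grothendieck pairs, lattices, thin groups}

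\begin{document}

\begin{abstract}
We show that, up to finite index, every arithmetic group of sufficiently large rational rank in a simple algebraic group contains a finitely generated subgroup of infinite index with the same profinite completion. This disproves the conjecture that arithmetic groups with the congruence subgroup property are Grothendieck rigid. For large \(n\), it follows that no noncocompact lattice in \(\Sp(n;\R)\) is absolutely solitary and that \(\SL_n(\Z)\) and \(\Sp(n;\Z)\) are not profinitely rigid.
\end{abstract}

\maketitle

\section{Introduction}

A basic test question in profinite rigidity asks whether the finite quotients of \(\SL_n(\Z)\) distinguish it from all other finitely generated residually finite groups. For arithmetic groups in general, one has to allow for a finite index ambiguity, because a typical higher rank lattice has non-isomorphic finite index subgroups with isomorphic profinite completions~\cite{WB}. Writing ``\(\approx\)'' for abstract commensurability, one arrives at the following notion from~\cite{Kam}.

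\begin{definition*}
A finitely generated residually finite group \(\Gamma\) is \emph{absolutely solitary} if \(\widehat{\Delta} \approx \widehat{\Gamma}\) implies \(\Delta \approx \Gamma\) for all finitely generated residually finite groups \(\Delta\).
\end{definition*}

If \(\Gamma\) is a higher rank arithmetic group with the congruence subgroup property (CSP), then by a theorem of R.\,Spitler~\cite{Spi}, any such \(\Delta\) virtually embeds in an arithmetic subgroup of an algebraic group with the same finite adele points. Whether this algebraic group is unique is a problem in Galois cohomology. To conclude that the embedding has finite index, one appeals to the following statement, which goes back to Platonov--Tavgen~\cite[Problem~2]{PT} and is the part of \cite[Conjecture~1]{Kam} that is used there.

\begin{conjecture*}
Every arithmetic group \(\Lambda\) with CSP is \emph{Grothendieck rigid}: no inclusion of a finitely generated proper subgroup \(\Delta < \Lambda\) induces an isomorphism \(\widehat{\Delta} \cong \widehat{\Lambda}\).
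\end{conjecture*}

Assuming the conjecture, H.\,Kammeyer~\cite{Kam} proved that the noncocompact lattices in \(\Sp(n;\R)\), \(n \ge 2\), and in four exceptional Lie groups are absolutely solitary. Under the same assumption, Kammeyer--Spitler~\cite{KS} essentially determined the solitary Chevalley groups, among them \(\SL_n(\Z)\) for \(n \ge 3\). Recently, Baumann--Kammeyer~\cite{BK} extended the classification to non-split groups. They remark that the conjecture appears not to have been decided for any arithmetic group with CSP. We show that it fails in every commensurability class of large rational rank, where CSP is known~\cite{Rag}.

\begin{theorem} \label{thm:main}
There is an absolute constant \(r_0\) with the following property. Let \(\mathbf{G}\) be a simply connected absolutely almost simple group over a number field \(k\) with \(\operatorname{rank}_k \mathbf{G} \ge r_0\), and let \(\Gamma \le \mathbf{G}(k)\) be arithmetic. Then some finite index subgroup \(\Gamma_0 \le \Gamma\) has a finitely generated subgroup \(\Delta_0\) of infinite index whose inclusion induces an isomorphism \(\widehat{\Delta_0} \cong \widehat{\Gamma_0}\). If \(\Gamma\) is \(\SL_n(\Z)\) or \(\Sp(n;\Z)\), one can take \(\Gamma_0 = \Gamma\).
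\end{theorem}

\begin{theorem} \label{thm:solitary}
No group \(\Gamma\) as in Theorem~\ref{thm:main} is absolutely solitary. For \(n > r_0\), the groups \(\SL_n(\Z)\) and \(\Sp(n;\Z)\) are not profinitely rigid.
\end{theorem}

In particular, the question treated conditionally in \cite[Theorem~4]{Kam} has an unconditional answer for all but finitely many \(n\), and the answer is the opposite of the predicted one.

\begin{theorem} \label{thm:symplectic}
For \(n \ge 2r_0\), no noncocompact lattice in \(\Sp(n;\R)\) is absolutely solitary.
\end{theorem}

The constant \(r_0\) is very large. Our method says nothing about groups of small rank, such as \(\SL_3(\Z)\) or the exceptional lattices in~\cite{Kam}. We also do not know whether \(\Delta_0\) can be chosen finitely presented.

\medskip
We outline the proof. Platonov--Tavgen~\cite{PT} found fibre products \(P < F \times Z\) of free groups with \(\widehat{P} = \widehat{F} \times \widehat{Z}\). Their method was developed by Bass--Lubotzky~\cite{BL} and Bridson--Grunewald~\cite{BG}, and Lubotzky~\cite{Lub} discussed its consequences for products of rank one lattices, should these have CSP. We use it inside a simple group. If a group \(\Delta\) contains \(P\), then all of \(F\) maps to \(\widehat{\Delta}\), although most of \(F\) is missing from \(\Delta\). We distribute a presentation of an arithmetic group \(\Lambda\) over finitely many subgroups \(F_m\), each commuting with a partner \(Z_m\), and let the fibre products generate \(\Delta\). The presentation then yields a homomorphism \(\Lambda \to \widehat{\Delta}\).

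For this homomorphism to have dense image, the partners must themselves occur in the presentation, which calls for new partners. We close this circle by using five copies of the construction, each of which accounts for the previous one. A binary code lets a number of partners that is polynomial in \(\log A\) account for \(A\) generators.

To see that \(\Delta\) has infinite index, we write its elements as words in reflections, interspersed with bounded matrices. These words are read along loops in a square complex, in the spirit of Stallings graphs and of Haglund--Wise~\cite{HW}. We then play ping-pong as for the reflection groups of Tits and Vinberg~\cite{Vin}. Outside the linear and orthogonal cases one cannot expect an invariant convex cone, and a sum of squares estimate takes its place. It plays a role similar to that of Rugh's complex cones~\cite{Rugh}.

\medskip
The proof of Theorem~\ref{thm:main} takes up Sections~\ref{sec:construction} to~\ref{sec:thin}. The other two theorems are deduced in Section~\ref{sec:consequences}.

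\section{Proof of Theorem~\ref{thm:main}: the construction} \label{sec:construction}

The construction depends on a large absolute constant \(N\) and on a large even integer \(\ell\) which may depend on \(\Gamma\). Both are specified in Section~\ref{sec:conclusion}. Words act from right to left.

\subsection{The ambient group}
If \(\operatorname{rank}_k \mathbf{G} > 8\), then \(\mathbf{G}\) is isogenous to the special unitary group of a hermitian or skew-hermitian form over a division algebra \(D\), or over \(D \times D^{\mathrm{op}}\) in inner type \(A\) \cite[Section~2.3]{PR}. The Witt index \(r\) is at least \(\frac12 \operatorname{rank}_k \mathbf{G}\). Choose a \(\Z\)-order \(R\) stable under the involution and let \(H\) be the hyperbolic plane over \(R\). Choose an \(R\)-lattice \(V\) on which the form is even and which has \(H^r\) as an orthogonal summand. Let \(\Lambda\) consist of those elements of the unitary group \(\mathrm{U}(V)\) which have finite order in its abelianization. It contains \(\mathrm{SU}(V)\) with finite index, so \(\Lambda \approx \Gamma\). For \(\Gamma = \SL_n(\Z)\) we take \(R = \Z \times \Z\) and \(\Lambda = \operatorname{GL}_n(\Z)\). For \(\Gamma = \Sp(n;\Z)\) we take \(\Lambda = \Gamma\).

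We use the following consequence of Friedrich's connectivity and cancellation theorems~\cite{Fri}. There is a constant \(r_1 \ge 3\) such that if a module \(V'\) as above has a summand \(H^{r_1}\), then the semisimplicial set of ordered tuples of mutually orthogonal hyperbolic pairs in \(V'\) is simply connected, and \(\mathrm{U}(V')\) is transitive on the tuples of each length up to three. The constant depends only on the unitary stable rank of \(R\), which is uniformly bounded for \(\Z\)-orders~\cite{MKV}.

Let \(I = I_+ \sqcup I_-\) be a finite set of \emph{sites}, of an absolute size to be determined in Section~\ref{sec:letters}. Give \(\Z^I\) the symmetric form with orthogonal basis \(\be_i\) and \((\be_i,\be_i) = \pm 1\) for \(i \in I_\pm\). We set \(r_0 = 2(|I| + r_1)\). Since \(H \cong -H\), we can write
\[ V = V_1 \perp (\Z^I \otimes H), \]
where \(V_1\) has a summand \(H^{r_1}\). The group \(\mathrm{O}(\Z^I)\) has finite abelianization, so it lies in \(\Lambda\). We call its elements \emph{scalar}. Fix a Euclidean norm on \(E = H \otimes_\Z \R\). We regard \(x \in \Z^I\) as the map \(E \to V \otimes \R\), \(\eta \mapsto x \otimes \eta\). Let \(x^* \colon V \otimes \R \to E\) be the contraction with \(x\), extended by zero on \(V_1\). Thus \(x^* y\) is multiplication by \((x,y)\).

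The \emph{support} of \(g \in \Lambda\) is the set of sites \(i\) for which \(g\) is not the identity on \(\be_i \otimes H\). Let \(\Lambda_J\) be the group of elements supported in \(J \subseteq I\). Fix a set \(F\) of three sites of each sign, and sites \(q_\pm \in F \cap I_\pm\). The four \emph{kinds} are the following subgroups:
\[ \mathrm{O}(\Z^I), \qquad \Lambda_F, \qquad \Lambda_{F \setminus \{q_\pm\}} \times \langle\, (q_\pm\ i) : i \in I_\pm \setminus F \,\rangle, \]
where \((q\ i)\) is a transposition of sites. By inspection,
\begin{equation} \label{eq:kind}
x^* g y \text{ is a real scalar if } g \text{ lies in a kind and } x,y \in \Z^{I \setminus F}.
\end{equation}
Call a scalar element \emph{basic} if it is supported on at most three sites and has entries in \([-3,3]\).

\begin{lemma} \label{lem:presentation}
The group \(\Lambda\) has a finite presentation with a generating set \(S \subset \Lambda\) containing the basic elements and with relations of the form \(g_1 g_2 = g_3\), such that the following holds.
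\begin{enumerate}[label=(\roman*),leftmargin=8mm]
\item Each \(s \in S\) occurs in a relation. It is the product of a scalar element with entries in \([-3,3]\), supported on at most five sites, and a commuting element of \(\Lambda_F\).
\item The terms of each relation lie in one kind, and together their supports contain at most five sites outside \(F\).
\end{enumerate}
\end{lemma}

\begin{proof}
By connectivity, \(\mathrm{U}(V' \perp H)\) is generated by \(\mathrm{U}(V')\) and an involution whenever \(V'\) has a summand \(H^{r_1}\). Hence \(\mathrm{U}(V) = \Lambda \cdot \mathrm{U}(V_1)\). Let \(J\) contain three sites \(p,q,i\) of the same sign. It follows that \(\Lambda_J\) is still transitive on the tuples of each length up to three in \(V_1 \perp (\Z^J \otimes H)\). By Brown's theorem on groups acting on simply connected complexes~\cite{Bro}, \(\Lambda_J\) is obtained from \(\Lambda_{J \setminus \{i\}}\) by adjoining \((q\ i)\), subject to commuting with \(\Lambda_{J \setminus \{q,i\}}\) and to the braid relation with \((p\ q)\). In particular, if \(J_0 \subseteq J\) and \(J_0\) has two sites of each sign, then \(\Lambda_J\) is generated by \(\Lambda_{J_0}\) and transpositions.

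Starting from \(F\), we add the sites one at a time, always with \(q = q_\pm\). We find that \(\Lambda\) is generated by \(\Lambda_F\) and the basic elements, subject to the following relations.
\begin{itemize}[leftmargin=8mm]
\item The relations of a finite presentation of the arithmetic group \(\Lambda_F\), whose generators include the basic elements in \(\Lambda_F\) and generators of \(\Lambda_{F \setminus \{q_\pm\}}\).
\item The relations \(\tau^2 = 1\) and \(\tau g = g' \tau\), for transpositions \(\tau\) and basic elements \(g\) and \(g' = \tau g \tau\). These also move every basic element into \(\Lambda_F\).
\item For \(i \in I_\pm \setminus F\), the transposition \((q_\pm\ i)\) commutes with the generators of \(\Lambda_{F \setminus \{q_\pm\}}\).
\end{itemize}
It remains to add the partial products in these relations as generators.
\end{proof}

\subsection{Fibre products}
By \cite[Theorem~A]{Bri}, there is a finitely presented acyclic group \(U\) which has no nontrivial finite quotient and contains every finitely presented group. By Higman's embedding theorem, it contains every finitely generated recursively presented group. We fix \(U\) and a finite generating set. The next lemma is the Platonov--Tavgen criterion, compare \cite[Section~5]{BG}.

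\begin{lemma} \label{lem:PT}
Let \(G_1, G_2\) be finitely generated groups with epimorphisms to \(U\). Then the fibre product \(P \le G_1 \times G_2\) is finitely generated and \(\widehat{P} \to \widehat{G_1} \times \widehat{G_2}\) is an isomorphism.
\end{lemma}

\begin{proof}
The kernels \(N_i\) are finitely generated as normal subgroups and dense in \(\widehat{G_i}\). This gives finite generation and surjectivity. Let \(K \trianglelefteq P\) have finite index. Then \(K_i = K \cap N_i\) is normal in \(G_i\). The centralizer of the finite group \(N_i/K_i\) in \(G_i/K_i\) has finite index, so it is a central extension of \(U\), and it splits. This yields a finite index subgroup \(G_i' \le G_i\) with \(G_i' \cap N_i = K_i\). The quotient of \(P \cap (G_1' \times G_2')\) by \(K_1 \times K_2\) is \(U\). Hence \(P \cap (G_1' \times G_2') \le K\), which proves injectivity.
\end{proof}

\subsection{Letters} \label{sec:letters}
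We now set up a finite alphabet of reflections, called \emph{letters}. Most of them belong to one of five \emph{systems}, indexed by \(j \in \Z/5\). We omit \(j\) when only one system is involved. The alphabet has to be fixed before the presentation complexes of Section~\ref{sec:complex} are built. So we first list all the local patterns that can occur in these complexes.

\smallskip
\emph{Classes.} For each pair \(\{j,j+2\}\), take \(44\) \emph{auxiliary classes} \(\alpha\), eleven for each kind. Each has a set \(K_\alpha\) of three letters of its own. The classes of system \(j\) are the auxiliary classes of the two pairs containing \(j\), and three \emph{main classes} \(\alpha = 1,2,3\). For the latter, \(K_\alpha\) will be a set of letters of system \(j-1\).

\smallskip
\emph{Types.} Let \(\nu\) be a positive integer. A system has the following \emph{types} \(t\), each with a set \(K_t\) of letters. Every class \(\alpha\) has a \emph{full} type with \(K_t = K_\alpha\). It also has \emph{filter} types, whose sets \(K_t \subseteq K_\alpha\) are the three singletons if \(\alpha\) is auxiliary, and \(2\nu\) subsets specified below if \(\alpha\) is main. Finally there are \(44\) \emph{plain} types with \(K_t = \emptyset\), eleven for each kind. The full type of an auxiliary class has the kind of that class. All other non-plain types have the scalar kind.

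\smallskip
\emph{Colors.} A \emph{number} is an element of \(\{1,\dots,400\}\). A \emph{color} \(c\) consists of a number \(\bar{c}\), a list of at most six pairs (type, set of numbers), a set of \emph{flat} numbers, and possibly a \emph{root class}. We add one dummy color \(c_*\) carrying no data.

\smallskip
\emph{Pieces.} A \emph{piece} \(m\) has a set \(C_m\) of colors with distinct numbers, and a set \(K_m\) of letters. Let \(\bar{C}_m\) be the set of these numbers. We take all pieces of the following three forms.
\begin{itemize}[leftmargin=8mm]
\item A \emph{cell piece} of type \(t\) has three or four colors, each of which lists \((t,\bar{C}_m)\). It has \(K_m = K_t\).
\item A \emph{flat piece} has one color other than \(c_*\), or two colors each of which has the number of the other among its flat numbers. It has \(K_m = \emptyset\).
\item A \emph{root piece} of class \(\alpha\) has the color \(c_*\) and two colors with root class \(\alpha\) and numbers \(1\) and \(2\). It has the full type of \(\alpha\), and \(K_m = K_\alpha\).
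\end{itemize}

\smallskip
\emph{Symbols.} Each system has a letter \(\varrho\) and the following \emph{symbols}: a \emph{guard} \(\gamma_i\) for each number \(i\), a set \(\cN_c = \cT_c \sqcup \{\rho_c, \sigma_c\}\) for each color \(c\), and two sets \(\cB_m\) and \(\cZ_m\) for each piece \(m\). The sets \(\cT_c\), \(\cB_m\), \(\cZ_m\) are copies of the generating set of \(U\). Every symbol \(s\) has two letters \(s', s''\) of its own and stands for the word \((s''s')^{\ell/2}\). The letters of \(\cZ_m\) are the \emph{partner letters} of \(m\), and also of the type of \(m\). One more letter \(*\) belongs to no system.

The total number \(A\) of letters is bounded by a polynomial in \(\nu\). Fix \(\nu\) with \(2^\nu \ge A\). The main classes of system \(j+1\) consist of the following letters of system \(j\).
\begin{itemize}[leftmargin=12mm]
\item[\(K_1\):] \(\varrho\), the letters of all \(\cN_c\), and those of \(\cB_m, \cZ_m\) for all cell and flat pieces \(m\).
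\item[\(K_2\):] \(\varrho\), the letters of all \(\cN_c\), and those of \(\cB_m, \cZ_m\) for all root pieces \(m\).
\item[\(K_3\):] \(\varrho\), and the letters of \(\rho_* = \rho_{c_*}\) and of the guards.
\end{itemize}
Encode the letters by binary strings of length \(\nu\). The filter sets of a main class are obtained by prescribing one digit. So in every class, the filter sets containing a letter \(k\) intersect in \(\{k\}\).

\smallskip
\emph{Matrices.} We declare that the partner letters of \(m\) commute with the letters in \(K_m\) and with the letters of \(\cB_m\), of \(\cN_c\) for \(c \in C_m\), and of \(\gamma_i\) for \(i \in \bar{C}_m\). No other distinct letters commute.

Besides \(F\), the set \(I\) consists of a site \(a \in I_+\) for each letter \(a\), and of \(N\) pairs \((i,i') \in I_+ \times I_-\) for each pair \(\{a,b\}\) of noncommuting letters. Start with \(v_a = \be_a\). For each of these pairs \((i,i')\), add \(2(\be_{i'} + \be_i)\) to \(v_a\) and \(2(\be_{i'} - \be_i)\) to \(v_b\). Then \((v_a,v_a) = 1\), and \((v_a,v_b) = -8N\) for noncommuting \(a,b\). We identify \(a\) with the scalar reflection \(1 - 2v_av_a^*\). Commuting letters have disjoint supports.

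Each site supports at most two letters. So for any five sites and any kind, there is a plain type of that kind whose partner letters are all supported away from these sites. The same is true of the full types of the auxiliary classes of a pair \(\{j,j+2\}\).

A \emph{variant} of a letter \(k\) is a reflection \(1 - 2vv^*\), where \(v\) arises from \(v_k\) by deleting some of the isotropic summands \(2w\). We have
\begin{equation} \label{eq:variant}
(v_k,v) = 1 \qquad \text{and} \qquad -8N \le (v_a,v) \le 0 \quad \text{for } a \ne k.
\end{equation}
Deleting one more summand \(2w\) amounts to conjugation by the basic element
\begin{equation} \label{eq:eichler}
x \longmapsto x + 2(x,w)\,\be_k - 2(x,\be_k)\,w - 2(x,w)\,w.
\end{equation}
The last variant, with \(v = \be_k\), is itself basic.

\subsection{The words attached to a class} \label{sec:words}
Pick \(u \in U\) of order three. Let \(M = \mathbb{F}_2[U]/\mathbb{F}_2[U](1+u+u^2)\), with generator \(\mu \ne 0\). The coinvariants of \(M\) vanish, so \(M \rtimes U\) has no nontrivial finite quotient. With \(\mathcal{C}\) denoting the set of colors, put
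\[ \Pi = \Big( \bigoplus_{\mathcal{C} \times \Z} M \Big) \rtimes (U \times \Z^{\mathcal{C}}). \]
Here \(U\) acts diagonally and the \(c\)-th factor \(\Z\) shifts \(\{c\} \times \Z\). This group is finitely generated and recursively presented. We fix an embedding \(\Pi \le U\).

Define a map \(\pi\) on the symbols other than the guards. It sends \(\cB_m\) and \(\cZ_m\) to the generators of \(U\). It sends \(\cT_c\) to the generators of the factor \(U\) of \(\Pi\), the symbol \(\sigma_c\) to the \(c\)-th shift, and \(\rho_c\) to \(\mu\) in the coordinate \((c,0)\). Let \(Z_m\) be the free group on \(\cZ_m\). Let \(F_m^0\) be the free group on \(\cB_m\) if \(m\) is a cell piece, and on \(\cB_m \cup \bigcup_{c \in C_m} \cN_c\) otherwise. Choose finitely many generators \((f,z)\) of the fibre product \(P_m^0 \le F_m^0 \times Z_m\) over \(\pi\).

Each class \(\alpha\) gets a finite set \(Y_\alpha\) of words. For the main classes of system \(j+1\), these are formed in system \(j\). The set \(Y_1\) consists of the words \(\varrho f z \varrho\) for the cell and flat pieces, and \(Y_2\) of those for the root pieces. The set \(Y_3\) consists of
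\[ \delta_i = \varrho \gamma_i \gamma_1^{-1} \varrho \quad (i \ne 1) \qquad \text{and} \qquad y_* = \gamma_1^{-1} \rho_* \varrho. \]
We put \(\delta_1 = 1\). Note that \(Y_\alpha\) consists of words in \(K_\alpha\).

For each pair \(\{j,j+2\}\), distribute \(S \setminus \{1\}\) among its auxiliary classes. We do this so that the share \(S_\alpha\) lies in the kind of \(\alpha\) and is supported away from the partner letters of its full type, in both systems. Let \(K_\alpha = \{a,b,c\}\). These letters generate a free product \(W\) of three groups of order two in the orthogonal group of a rational form of signature \((2,1)\). The subgroup \(\langle (ab)^2, (bc)^2 \rangle\) is Zariski dense in the identity component. By strong approximation for the spin cover~\cite{MVW}, its congruence closure has finite index in that of \(W\). The congruence kernel of \(\Lambda\) is finite~\cite{Rag}. Hence the closure of \(\langle (ab)^2, (bc)^2 \rangle\) in the profinite topology of \(\Lambda\) contains a finite index subgroup \(W_0 \le W\).

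Let \(\Theta_\alpha\) be the following graph with base vertex \(o\). Take two cycles at \(o\) spelling \((ab)^2\) and \((bc)^2\). For each \(s \in S_\alpha\), add two paths starting at \(o\) which spell reduced words \(w_s, w_s' \in W_0\). Fold edges with the same letter at the same vertex. We choose the words so that the paths end in leaves, their last \(\ell\) edges are disjoint from the rest of the graph, and \(w_s\), \(w_s'\) end in \(b\), \(c\) respectively. Suitable powers of distinct words of equal length which begin with \(a\) followed by \(c\) will do. Finally, join the end of \(w_s\) to the end of \(w_s'\) by an edge labelled \(s\). Let \(Y_\alpha\) consist of the loops \((ab)^2\), \((bc)^2\), and \(w_s'^{-1} s\, w_s\) for \(s \in S_\alpha\).

\subsection{The complexes} \label{sec:complex}
For each system we build a finite graph \(X\) with edge labels \(g_{ee'} = g_{e'e}^{-1} \in \Lambda\). It is a union of \emph{cells}. These are complete graphs on three or four vertices on which \(g_{ee'}g_{e'e''} = g_{ee''}\), and each has a type. A \emph{ladder} is a sequence of edges, the \emph{rungs}, such that consecutive rungs span a cell. The two \emph{sides} of this cell carry the same label, which conjugates one rung to the next. In a \emph{flat ladder} the sides have label \(1\) and are called \emph{flat edges}. Unless stated otherwise, a flat ladder has five cells.

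\begin{enumerate}[label=(X\arabic*),leftmargin=12mm]
\item For each relation of Lemma~\ref{lem:presentation}, take a triangle with its three terms as labels.
\item Let \(\alpha\) be a class of the system and \(y = k_n \cdots k_1 \in Y_\alpha\), where each \(k_i\) is a letter or lies in \(S_\alpha\). Put \(y_i = k_i \cdots k_1\). For \(2 \le i \le n\), take a triangle with labels \(y_{i-1}, k_i, y_i\). Join the two edges \(y_i\) of consecutive triangles by a flat ladder. Attach a flat ladder to the edge \(y_n\), and call its last rung a \emph{root edge} of class \(\alpha\). All these cells have the full type of \(\alpha\).
\item To each edge \(k_i\) in (X2) which is a letter \(k\), attach a flat \emph{filter ladder}, with one cell of each filter type of \(\alpha\) whose set contains \(k\). Continue it by a \emph{variant ladder}, whose sides are elements~\eqref{eq:eichler} and whose rungs run through variants from \(k\) down to the last one. Its cells get any filter type of \(\alpha\) whose set contains \(k\).
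\item The edges in (X1), the edges \(k_i \in S_\alpha\) in (X2), and the sides and last rungs of the variant ladders are labelled by elements of \(S\). For each \(s \in S\), list those labelled \(s\) and join consecutive ones by a flat ladder.
\end{enumerate}

Each cell in (X1) and (X4) gets a plain type whose kind contains its labels and whose partner letters are supported away from them. In all cases, the labels of a cell commute with the partner letters of its type.

A vertex lies in at most six cells. So we can assign numbers \(\bar{e}\) to the vertices such that vertices at distance one or two have different numbers, and such that \(1\) and \(2\) occur exactly at the root edges, with \(g_{ee'} = y\) for \(\bar{e} = 1\), \(\bar{e}' = 2\). The color \(c(e)\) records \(\bar{e}\), the type and the set of numbers of each cell at \(e\), the numbers of the neighbors along flat edges, and the class of the root edge at \(e\), if there is one. The colors and the type of any cell then form a cell piece.

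Let \(m\) be a cell piece. A vertex \(e\) with \(c(e) \in C_m\) lies in a unique cell with set of numbers \(\bar{C}_m\), and this cell has the type of \(m\). This partitions the vertices with color in \(C_m\) into \emph{blocks}. Two of them lie in the same block if and only if they are adjacent.

Place the vertices of color \(c\) at distinct points of \(\{c\} \times \Z\). If \(e\) is placed at \((c,i)\), put
\[ w_e = \sigma_c^i \rho_c \sigma_c^{-i}, \qquad \mu_e = \pi(w_e), \qquad x_{ee'} = w_e\, \gamma_{\bar{e}}\, g_{ee'}\, \gamma_{\bar{e}'}^{-1}\, w_{e'}^{-1}. \]

\subsection{The subgroup}
We enlarge \(F_m^0\) to a group \(F_m\) with homomorphisms \(F_m \to \Lambda\) and \(\pi \colon F_m \to U\). The new generators are named after their images in \(\Lambda\).
\begin{itemize}[leftmargin=8mm]
\item For a cell piece, add \(\cT_c\) for \(c \in C_m\). Also add \(x_{ee'}\) for \(e,e'\) in a common block, subject to \(x_{ee'}x_{e'e''} = x_{ee''}\), with \(\pi(x_{ee'}) = \mu_e \mu_{e'}^{-1}\).
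\item For a flat piece with two colors \(c,c'\), add \(\gamma_{\bar{c}} \gamma_{\bar{c}'}^{-1}\), with trivial image in \(U\).
\item For a root piece of class \(\alpha\), add \(\gamma_1\gamma_2^{-1}\) and \(\gamma_1 y \gamma_1^{-1}\) for \(y \in Y_\alpha\), with trivial image in \(U\).
\end{itemize}
The images of \(F_m\) and \(Z_m\) in \(\Lambda\) commute. Let \(P_m \le F_m \times Z_m\) be the fibre product over \(\pi\), and map it to \(\Lambda\) by \((f,z) \mapsto \varrho f z \varrho\).

Let \(\Delta \le \Lambda\) be generated by the images of all \(P_m\) and by all \(Y_\alpha\), for all five systems. It is finitely generated by Lemma~\ref{lem:PT}. We will show that \(\widehat{\Delta} \to \widehat{\Lambda}\) is an isomorphism and that \(\Delta\) has infinite index. Both properties pass to \(\Delta \cap \Lambda_0 \le \Lambda_0\) for every finite index subgroup \(\Lambda_0 \le \Lambda\), so Theorem~\ref{thm:main} will follow.

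\section{Proof of Theorem~\ref{thm:main}: the profinite completion} \label{sec:profinite}

By Lemma~\ref{lem:PT}, the map \(P_m \to \Delta\) extends to a continuous homomorphism \(\varphi_m \colon \widehat{F_m} \times \widehat{Z_m} \to \widehat{\Delta}\). By density, \(\varphi_m(f)\) maps to \(\varrho f \varrho\) in \(\widehat{\Lambda}\) for every \(f \in F_m\). If \(\pi(f) = 1\), then \(\varphi_m(f)\) is the element \(\varrho f \varrho\) of \(\Delta\).

\begin{lemma} \label{lem:glue}
Let \(m,m'\) be pieces with a common color \(c\). Suppose \(f \in F_m\) and \(f' \in F_{m'}\) have the same image in \(\Lambda\) and in \(U\), and the latter is \(\mu\) in one or two coordinates of \(\bigoplus M\) and zero in the others. Then \(\varphi_m(f) = \varphi_{m'}(f')\). Moreover, \(\varphi_m = \varphi_{m'}\) on \(\cT_c\).
\end{lemma}

\begin{proof}
Map the free group on \(\cT_c\) and one more generator to \(F_m\) and \(F_{m'}\), using \(f\) and \(f'\). Its image in \(U\) is isomorphic to \(M \rtimes U\), which has no nontrivial finite quotient. So the kernel of the map to \(U\) is profinitely dense. On this kernel the two homomorphisms to \(\widehat{\Delta}\) agree, hence they agree everywhere. The same argument applies to \(\cT_c\) alone.
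\end{proof}

Fix a system. By the lemma, the following elements do not depend on the choice of \(m\):
\[ \hat{x}_{ee'} = \varphi_m(x_{ee'}), \qquad \hat{w}_e = \varphi_m(w_e), \qquad \theta = y_* \, \varphi_m(\rho_*)^{-1}. \]
Here \(m\) is a cell piece, a flat or root piece, and a root piece, respectively, which contains the colors involved. Put
\[ \hat{t}_e = \hat{w}_e\, \delta_{\bar{e}}\, \theta^{-1}, \qquad \hat{g}_{ee'} = \hat{t}_e^{-1}\, \hat{x}_{ee'}\, \hat{t}_{e'}. \]
In \(\widehat{\Lambda}\), the element \(\theta\) maps to \(\gamma_1^{-1}\varrho\). So \(\hat{t}_e\) maps to \(\varrho w_e \gamma_{\bar{e}}\), and \(\hat{g}_{ee'}\) maps to \(g_{ee'}\). These lifts have three properties.

First, \(\hat{g}_{ee'}\hat{g}_{e'e''} = \hat{g}_{ee''}\) on every cell, because the \(x_{ee'}\) satisfy this relation in the corresponding group \(F_m\).

Second, \(\hat{g}_{ee'} = 1\) on flat edges. Indeed, Lemma~\ref{lem:glue}, applied to a cell piece and the flat piece with colors \(c(e), c(e')\), gives \(\hat{x}_{ee'} = \hat{w}_e \delta_{\bar{e}} \delta_{\bar{e}'}^{-1} \hat{w}_{e'}^{-1}\).

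Third, \(\hat{g}_{ee'} = y \in \Delta\) on the root edge of \(y\). To see this, let \(m\) be the root piece containing \(c(e), c(e')\), and let \(f = \gamma_1 y \gamma_1^{-1} \in F_m\). Lemma~\ref{lem:glue} gives \(\hat{x}_{ee'} = \hat{w}_e \varphi_m(f) \delta_2^{-1} \hat{w}_{e'}^{-1}\). Since \(\pi(\rho_*^{-1} f \rho_*) = 1\), we obtain
\[ \hat{g}_{ee'} = \theta \varphi_m(f) \theta^{-1} = y_* \cdot \varrho \rho_*^{-1} \gamma_1 y \gamma_1^{-1} \rho_* \varrho \cdot y_*^{-1} = y. \]

By the first two properties, all rungs of a flat ladder have the same lift. By (X4), the listed edges with label \(s \in S\) therefore have a common lift \(\psi_j(s)\). By (X1), this defines a homomorphism \(\psi_j \colon \Lambda \to \widehat{\Delta}\), whose composition with \(\widehat{\Delta} \to \widehat{\Lambda}\) is the canonical map. Going back along the ladders (X3) and then through the triangles (X2), we find that \(\hat{g}_{ee'} = \psi_j(g_{ee'})\) on all edges of \(X\). The third property now says that
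\begin{equation} \label{eq:absorb}
\psi_j(y) = y \quad \text{for all } y \in Y_\alpha \text{ and all classes } \alpha \text{ of system } j.
\end{equation}

The subgroup on which \(\psi_j\) and \(\psi_{j+2}\) agree is closed in the profinite topology of \(\Lambda\). Let \(\alpha\) be an auxiliary class of \(\{j,j+2\}\). By~\eqref{eq:absorb}, this subgroup contains \((ab)^2\) and \((bc)^2\), hence \(W_0\). It also contains \(w_s'^{-1} s\, w_s\), hence \(s\), for all \(s \in S_\alpha\). Thus it contains \(S\). So the five maps \(\psi_j\) are one homomorphism \(\psi\).

Let \(G\) be the closure of \(\psi(\Lambda)\) in \(\widehat{\Delta}\). By~\eqref{eq:absorb}, it contains every \(Y_\alpha\). Since \(P_m^0\) is dense in \(\widehat{F_m^0} \times \widehat{Z_m}\), the group \(G\) contains \(\varphi_m(F_m^0 \times Z_m)\) for every piece of every system. In particular, it contains all \(\hat{w}_e\), \(\theta\), and \(\hat{t}_e\). By the flat pieces with one color, it contains all \(\varphi_m(\cT_c)\). The remaining generators of the groups \(F_m\) are mapped to elements of the form \(\hat{t}_e \psi(g_{ee'}) \hat{t}_{e'}^{-1}\), \(\delta_i \delta_{i'}^{-1}\), or \(\theta^{-1} y \theta\), which lie in \(G\) as well. So \(G\) contains \(\Delta\), and \(G = \widehat{\Delta}\).

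Thus \(\psi\) extends to a surjection \(\widehat{\Lambda} \to \widehat{\Delta}\) which is a section of \(\widehat{\Delta} \to \widehat{\Lambda}\). Both maps are therefore isomorphisms.

\section{Proof of Theorem~\ref{thm:main}: infinite index} \label{sec:thin}

We consider graphs with two sorts of edges. A \emph{letter edge} carries a letter, and no letter occurs twice at a vertex. A \emph{label edge} carries an element of \(\Lambda\), which is inverted when the edge is reversed. The \emph{value} of a path is the product of the elements along it. A graph is \emph{square complete} if any two letter edges at a vertex with distinct commuting letters span a square whose opposite sides carry the same letter. We will construct such a graph in which every element of \(\Delta\) is the value of a loop.

\subsection{Positions}
Fix a system. The \emph{colors of} \(\xi \in \Pi\) are those \(c\) for which \(\xi\) has a nonzero \(c\)-th shift or a nonzero coordinate in \(\{c\} \times \Z\). Let \(L_m \le \Pi\) be the group of elements with colors in \(C_m\). For flat and root pieces, put \(Q_m = L_m\). For a cell piece, let \(Q_m \le L_m\) consist of the elements without shift whose nonzero coordinates lie at vertices of \(X\) and sum to zero on every block.

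Let \(\mathcal{U}_m\) be the Cayley graph of \(U\) in which, for \(z \in \cZ_m\), a path of \(\ell\) edges spelling \(z\) leads from \(u\) to \(u\pi(z)^{-1}\). The group \(Q_m \le U\) acts on it from the left. Put \(\Omega_m = L_m \times_{Q_m} \mathcal{U}_m\), and glue each \(\Omega_m\) to the set \(\Pi\) by \([\xi,1] = \xi\). The vertices of the resulting graph are the \emph{positions}. Those in \(\Pi\) are \emph{shared} and the others are \emph{private}. Distinct shared positions are at distance at least \(\ell\).

At a shared position, all guards and all symbols in the sets \(\cN_c\) are \emph{defined}. On \(\Omega_m\), those which commute with \(\cZ_m\) are defined. The symbols in \(\cB_m\) are defined on the component \([1,\mathcal{U}_m]\). Symbols other than guards move positions by left multiplication with their image under \(\pi\).

Call \(\xi \in \Pi\) \emph{active} if it has no shift, its nonzero coordinates lie at vertices of \(X\), and for some cell piece \(m\) with \(\xi \in L_m\), exactly one block has nonzero coordinate sum. Blocks are determined by adjacency, so the condition then holds for every such \(m\). Choose a vertex of this block with nonzero coordinate and call it the \emph{center} of \(\xi\). For a cell piece \(m\), the shared positions in a component of \(\Omega_m\) form a coset \(\xi Q_m\). So either none of them is active, or all are active with centers in the same block. The positions \(1\) and \(\xi_* = \pi(\rho_*)\) are not active, and \(\xi_*\) lies in \(\Omega_m\) only for root pieces.

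Suppose we are given the following data. For each position \(\xi\), a graph \(\Phi_\xi\), the \emph{fibre}, has a marked vertex for each guard defined at \(\xi\). For each component of \(\Omega_m\), a graph \(\Phi^m\) has marked vertices for the guards with numbers in \(\bar{C}_m\). It is embedded in all fibres over this component, respecting the marks, and it equals the fibre at private positions. Over \(\xi_*\), all marked vertices equal one vertex \(o\). The \emph{total graph} of these data is formed as follows.
\begin{itemize}[leftmargin=8mm]
\item Take the graph of positions and, disjointly, all fibres.
\item For each symbol \(s\) defined at \(\xi\) other than a guard, add a path spelling \(s\) from \(\xi\) to \(\pi(s)\xi\). For each guard \(\gamma_i\) defined at \(\xi\), add a path spelling \(\gamma_i^{-1}\) from \(\xi\) to its marked vertex in \(\Phi_\xi\).
\item For each edge of \(\Omega_m\) from \(\xi\) to \(\xi'\), add parallel edges with the same letter. They join corresponding vertices of the two copies of \(\Phi^m\), and of those paths starting at \(\xi\) and \(\xi'\) whose symbols commute with \(\cZ_m\). These edges and the edges of \(\Omega_m\) are the \emph{partner edges}.
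\item Join the position \(1\) to \(o\) by an edge with letter \(\varrho\).
\end{itemize}

\subsection{Fibres}
Let \(\cG_j^\flat\) be the total graph of system \(j\) in which all fibres are points. It is square complete. Let \(\Psi\) be the wedge at \(o\) of \(\cG_{j-1}^\flat\) and of the graphs \(\Theta_\alpha\) for the auxiliary classes of system \(j\). It is square complete too, because systems \(j\) and \(j-1\) have no auxiliary class in common.

For a type \(t\), let \(\Psi_t\) be the component of \(o\) in the subgraph of \(\Psi\) with letters in \(K_t\). If \(t\) is the full type of an auxiliary class \(\alpha\), we include the label edges, so that \(\Psi_t = \Theta_\alpha\). For the full type of any class \(\alpha\) we write \(\Psi_\alpha\). Each \(y \in Y_\alpha\) is spelled by a loop at \(o\) in \(\Psi_\alpha\).

To each vertex \(e\) and cell \(\tau\) of \(X\), we attach graphs \(\Phi(e)\) and \(\Phi(\tau)\). They have marked vertices \(p(e')\), for \(e'\) equal or adjacent to \(e\) and for \(e' \in \tau\), respectively.

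Call the cells in (X2) and in the filter ladders \emph{rich}. Call their vertices rich as well, except those on the last rung of a filter ladder. For the three vertices of the \(i\)-th triangle of \(y\), let \(p\) be the points reached after \(0\), \(i-1\), and \(i\) steps along the loop \(y\). Keep \(p\) constant along the flat edges of rich cells. For the vertices and cells in (X2), put \(\Phi(e) = \Phi(\tau) = \Psi_\alpha\). To the \(i\)-th cell of a filter ladder, and to the vertices of its far rung if these are rich, attach the component of their marked vertices in the subgraph of \(\Psi\) whose letters lie in all of the first \(i\) filter sets. For the last cell, this is a single edge with the letter \(k\).

If \(e\) is not rich, let \(\Phi(e)\) be the complete graph on the set of elements \(p(e') = g_{e'e} \in \Lambda\), including \(p(e) = 1\). The edge from \(g\) to \(g'\) has value \(g'g^{-1}\). If \(\tau\) is not rich, define \(\Phi(\tau)\) in the same way from any \(e \in \tau\), using only \(e' \in \tau\). The edges of these \emph{complete fibres} are label edges, with one exception: the edge given by the last rung of a filter ladder is a letter edge.

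Let \(\tau\) have type \(t\) and let \(e \in \tau\). Then \(\Phi(\tau)\) embeds in \(\Phi(e)\), respecting the marks, and for \(e' \in \tau\) it contains a path of value \(g_{ee'}\) from \(p(e')\) to \(p(e)\). Moreover:
\begin{equation} \label{eq:closed}
\parbox{0.85\textwidth}{\(\Phi(\tau)\) contains each label edge of \(\Phi(e)\) with both ends in \(\Phi(\tau)\), and each letter edge of \(\Phi(e)\) with letter in \(K_t\) and one end in \(\Phi(\tau)\).}
\end{equation}
For rich \(e\), this follows from the definition by components. For the other vertices, only the exceptional letter edge needs attention. It lies in \(\Phi(\tau)\) for the two cells containing its rung. The only other cell with \(K_t \ne \emptyset\) which can meet it is the second cell of the variant ladder. That cell misses it, since the first two side labels involve different sites.

Now we choose the fibres. If \(\xi\) is active with center \(e\), let \(\Phi_\xi = \Phi(e)\). The guard \(\gamma_i\) ends at \(p(e')\) if \(e\) has a neighbor \(e'\) with number \(i\), and at \(p(e)\) otherwise. At all other shared positions, let \(\Phi_\xi = \Psi\), with all guards ending at \(o\). The graphs \(\Phi^m\) are as follows.
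\begin{itemize}[leftmargin=8mm]
\item For a cell piece of type \(t\), take \(\Phi(\tau)\) on a component whose centers lie in the block of the cell \(\tau\). Take \(\Psi_t\) on the other components.
\item For a flat piece, take the common end point of its guards.
\item For a root piece of class \(\alpha\), take \(\Psi_\alpha\), with both guards ending at \(o\).
\end{itemize}
The last two choices are possible because the center of an active \(\xi \in L_m\) has its color in \(C_m\). So it lies on a flat edge or a root edge with the required numbers. Let \(\cG_j\) be the total graph.

For a main class \(\alpha\) of system \(j+1\), the component of \(o\) with letters in \(K_\alpha\) is the same in \(\cG_j\) as in \(\cG_j^\flat\). Indeed, for \(K_1\) it meets the fibres and guard paths only in \(o\). For \(K_2\) it meets them only in the vertices \(o\) over root pieces. For \(K_3\) it meets them only in the guard paths over the inactive positions \(1\) and \(\xi_*\).

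We can thus assemble a single graph \(\cG\). In each \(\cG_j\), delete the fibre over \(\xi_*\) except for \(o\). Glue the five graphs and all \(\Theta_\alpha\) at \(o\). The partner edges which ended in a deleted subgraph \(\Psi_\alpha\) are reattached to the identical subgraph of \(\cG_{j-1}\), or to \(\Theta_\alpha\). Finally, attach a leaf to \(o\) by an edge with the letter \(*\).

The graph \(\cG\) is square complete. Indeed, of two commuting letters one is a partner letter of a piece \(m\). If its edge lies inside a fibre, so does the other edge, and fibres are square complete. Otherwise its edge is a partner edge. The other edge then lies on the path of a symbol commuting with \(\cZ_m\), or it has its letter in \(K_m\). In the latter case it lies in \(\Phi^m\), by~\eqref{eq:closed} or by the definition of \(\Psi_t\). In both cases the square was added in the construction.

Every element of \(\Delta\) is the value of a loop at \(o\). For the sets \(Y_\alpha\) we have seen this. Each generator \(f\) of \(F_m\) is the value of a path from \([1,u]\) to \([1,\pi(f)u]\), for any \(u \in U\). For example, \(w_{e'}^{-1}\) leads from \([1,u]\) to \([\mu_{e'}^{-1},u]\). This position lies in the component of the active position \(\mu_{e'}^{-1}\), so \(\gamma_{\bar{e}}\, g_{ee'} \gamma_{\bar{e}'}^{-1}\) is the value of a loop there. Then \(w_e\) leads to \([1,\mu_e\mu_{e'}^{-1}u]\). An element \(z \in Z_m\) leads from \([1,u]\) to \([1,u\pi(z)^{-1}]\). So for \((f,z) \in P_m\), the element \(fz\) is the value of a loop at the position \(1\).

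\subsection{Shortest paths}
The \emph{squares} of \(\cG\) are those of commuting letters, and those formed by two parallel partner edges of \(m\) and two copies of a label edge of \(\Phi^m\). In the second case, the label is supported away from the partner letter and lies in the kind of the type of \(m\).

A label edge lies in a copy of some \(\Theta_\alpha\) or in a complete fibre. The letter edges at its ends are edges of that graph, guard edges, and partner edges. The partner letters which occur there belong to one system or to one auxiliary class. So no two of them commute.

Pass to the cover of \(\cG\) which records the value of a path. Fill in the squares, and the cubes spanned by pairwise commuting letters. By the last paragraph, a label edge is never one of three edges which pairwise span squares. So all links are flag complexes, and the universal cover is a CAT(0) cube complex.

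Let \(1 \ne \delta \in \Delta\). Among the loops at the leaf with value \(*\,\delta\,*\), choose a shortest one. It lifts to a geodesic. We use the standard description of geodesics by hyperplanes~\cite{Sag}. The edges of our path are dual to distinct hyperplanes. Write \(x \prec y\) if the edge \(x\) comes before \(y\) and their hyperplanes do not cross. This is a partial order. Consecutive edges are incomparable exactly when they span a square. Every linear extension of the order is realized by a path with the same length and value, which is again shortest.

Label edges are pairwise comparable, and incomparable letter edges carry distinct commuting letters. By minimality, none of these paths backtracks or uses two consecutive edges of a complete fibre. Let \(\mathcal{P}\) be the poset of letter edges. Its antichains have at most \(A\) elements. The first and the last edge are its least and greatest elements \(0\) and \(\infty\). For \(j \preceq i\), let \(h(j,i)\) be the largest number of steps in a chain from \(j\) to \(i\) in \(\mathcal{P}\). From now on, \(i\) and \(j\) denote elements of \(\mathcal{P}\).

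\begin{lemma} \label{lem:order}
\begin{enumerate}[label=(\roman*),leftmargin=8mm]
\item For label edges \(x \prec y\), at least \(\ell\) letter edges \(q\) satisfy \(x \prec q \prec y\).
\item If \(h(j,i) = 1\), then \(j\) and \(i\) carry distinct noncommuting letters. If moreover \(j \prec x \prec i\) for a label edge \(x\) whose value is not in \(S^{\pm 1}\), then both letters belong to the system in whose fibre \(x\) lies.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that \(x\) and \(y\) are consecutive label edges, and that the subpath between them consists exactly of the edges \(q\) in question. Suppose it is shorter than \(\ell\). Then it traverses no guard path completely and passes over at most one shared position. Over inactive shared positions and over root pieces, all guards end at \(o\), at distance at least \(\ell\) from the label edges. Hence the subpath misses the subgraphs \(\Psi_1, \Psi_2, \Psi_3\) along which the next system was reattached.

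Suppose the subpath contains a partner edge. If \(x\) lay over a private position, all edges before the first partner edge would commute with it. It could then be moved next to \(x\), where the two span a square. This contradicts their comparability. So \(x\), and likewise \(y\), lies over a shared position, and it is the same one. The partner edges thus describe a closed walk of length less than \(\ell\) through the positions. This walk turns back at a private position. There the same partner letter occurs twice with only commuting letters in between, contrary to minimality.

So there are no partner edges. Guard edges would now have to backtrack, so \(x\), \(y\), and the subpath lie in one fibre. In a complete fibre this contradicts minimality. In \(\Theta_\alpha\) it contradicts the choice of the words \(w_s, w_s'\).

(ii) By (i), and as we will have \(\ell \ge 1\), at most one label edge lies strictly between \(j\) and \(i\) in the order. If there is none, \(j\) and \(i\) can be made consecutive, and the claim follows from square completeness. Otherwise we can make \(j,x,i\) consecutive. If \(x\) lies in a complete fibre, then \(j\) and \(i\) are not edges of this fibre, which gives the last assertion.

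Suppose the two letters are equal or commute. A guard has only one end point in a fibre. The two letters next to a label edge in \(\Theta_\alpha\) differ. Guard letters and letters of \(\Theta_\alpha\) never commute. So one of the two edges, say \(j\), is a partner edge of a piece \(m\), and one end of \(x\) lies in \(\Phi^m\). If \(i\) is a partner edge of \(m\) or belongs to a guard commuting with \(\cZ_m\), then both ends of \(x\) lie in \(\Phi^m\), and so does \(x\). Otherwise \(i\) is an edge of \(\Theta_\alpha\) with a letter \(k \in K_m\). If \(m\) had the filter type \(\{k\}\), then \(\Phi^m\) would be a single \(k\)-edge, and \(k\) would occur at both ends of \(x\). So \(m\) has the full type, and again \(x\) lies in \(\Phi^m\). Thus \(j\) and \(x\) span a square, which contradicts \(j \prec x\).
\end{proof}

\subsection{A growth estimate}
The next lemma concerns an arbitrary finite poset \(\mathcal{P}\) with least element \(0\) and greatest element \(\infty \ne 0\), whose antichains have at most \(A\) elements. Call a pair \(j \prec i\) \emph{far} if \(h(j,i) > 20\) and no element is incomparable with both \(j\) and \(i\). Call it \emph{near} otherwise.

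\begin{lemma} \label{lem:growth}
Let \(C \ge 1\) and let \(N\) be sufficiently large in terms of \(A\) and \(C\). Suppose vectors \(\eta_i\) in a Euclidean space satisfy \(\eta_i = \sum_{j \prec i} J_{ij}\eta_j\) for \(i \ne 0\). With \(h = h(j,i)\), assume that
\begin{enumerate}[label=(\alph*),leftmargin=8mm]
\item \(\|J_{ij}\| \le CN^2 2^h\),
\item \(J_{ij}\) is a real scalar and \(J_{ij} \ge -CN2^h\) if the pair is near,
\item \(J_{ij} \ge N\) if \(h = 1\).
\end{enumerate}
Then \(|\eta_\infty| \ge \frac{N}{8} |\eta_0|\).
\end{lemma}

\begin{proof}
For given \(i\) and \(h\), the elements \(j\) with \(h(j,i) = h\) form an antichain. So there are at most \(A\) of them.

\smallskip
\emph{Step 1: positive coefficients.} Put \(\lambda = 32AC\) and define \(\zeta_i\) by \(\eta_i = \sum_{j \preceq i} \lambda^{h(j,i)}\zeta_j\). Then \(\zeta_i = \sum_{j \prec i} W_{ij}\zeta_j\) for \(i \ne 0\), where
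\[ W_{ij} = \sum_{j \preceq q \prec i} \lambda^{h(j,q)} J_{iq} - \lambda^{h(j,i)}. \]
Let \(h = h(j,i)\). As \(h(j,q) \le h - h(q,i)\), assumption (a) gives \(\|W_{ij}\| \le N^2\lambda^h\). If \(j \prec i\) is near, so are all the pairs \(q \prec i\) in the sum. One of them has \(h(q,i) = 1\) and \(h(j,q) = h-1\). So \(W_{ij}\) is then a scalar, and
\[ W_{ij} \ge N\lambda^{h-1}\big(1 - 8AC/\lambda - \lambda/N\big) \ge N/2. \]
We claim that
\begin{equation} \label{eq:claim}
|\zeta_t| \ge \tfrac12 W_{tj}\,|\zeta_j| \quad \text{for all near pairs } j \prec t.
\end{equation}
The claim gives \(|\zeta_j| \le (4/N)^{h(j,\infty)}|\zeta_\infty|\). Hence \(|\eta_\infty| \ge \frac12|\zeta_\infty| \ge \frac{N}{8}|\eta_0|\), as required. We prove~\eqref{eq:claim} by induction on \(t\).

\smallskip
\emph{Step 2: expansion.} A \emph{descent} is a descending chain \(D\) starting at \(t\) all of whose steps are near. Its weight \(w(D)\) is the product of the scalars \(W\) along it. In \(\langle \zeta_t,\zeta_t \rangle\), substitute the recursion into the first factor. Then keep substituting it into the factor whose index comes later in a fixed linear extension. In each resulting term, stop when the two indices agree again or when a far step is taken. The terms of the first sort add up to
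\[ \Sigma = \sum w(D)\,w(D')\,|\zeta_s|^2, \]
where \(D,D'\) run through the pairs of descents with a common end \(s \ne t\) and no common element besides \(t\) and \(s\). In particular, \(\Sigma \ge W_{tj}^2|\zeta_j|^2\) for near \(j \prec t\). So it suffices to bound the remaining terms by \(\Sigma/2\).

Consider a term in which one factor has taken a far step from \(i\) to \(j\). If the index of the other factor is not yet below \(i\), expand that factor further until it is. Each of these additional steps but the last joins two elements incomparable with \(i\), so it is near. Let the last step of the other factor lead from \(i'\) to \(j' \prec i\). Then \(i' \not\prec i\). Since \(j \prec i\) is far, this forces \(j \prec i'\). So the remaining terms are bounded in total by
\[ 2 \sum_{D,D'} w(D)\,w(D') \sum_{j,j'} N^4 \lambda^{h(j,i)+h(j',i')}\,|\zeta_j|\,|\zeta_{j'}|. \]
Here \(D,D'\) are descents with only \(t\) in common, with ends \(i,i'\). The elements \(j,j'\) lie strictly below both \(i\) and \(i'\), and \(h(j,i) > 20\).

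\smallskip
\emph{Step 3: comparison with \(\Sigma\).} Fix \(D,D'\). For \(s\) strictly below \(i\) and \(i'\), put \(n = h(s,i) + h(s,i')\). Choose \(s\) so that \(B = N^{n/2}|\zeta_s|^2\) is maximal. Then \(|\zeta_j| \le B^{1/2}N^{-h(j,i)/4}\), and similarly for \(j'\). For large \(N\), the inner sum is therefore at most
\[ A^2N^4 B \sum_{h > 20,\ h' \ge 1} (\lambda N^{-1/4})^{h+h'} \le B. \]

Prolong \(D\) and \(D'\) to \(s\) by chains of maximal length. This multiplies the product of the weights by at least \((N/2)^n\). Cut both prolonged descents at their first common element \(p \ne t\). This element lies on one of the added chains, so \(h(s,p) \le n\), and both discarded tails have at most \(n\) steps. By induction, \(|\zeta_p|\) is at least \(2^{-n}|\zeta_s|\) times the weight of either tail. The truncated pair thus contributes to \(\Sigma\) a term of size at least
\[ (N/8)^n\, w(D)\,w(D')\,|\zeta_s|^2 = (\sqrt{N}/8)^n\, w(D)\,w(D')\,B. \]

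Given the truncated pair and \(n\), there are at most \((A+1)^n\) possibilities for each tail. There are then at most \(n\) possibilities for \((D,D')\). So the remaining terms are bounded by
\[ 2\,\Sigma \sum_{n \ge 2} n \big(8(A+1)^2/\sqrt{N}\big)^n, \]
which is at most \(\Sigma/2\) for large \(N\).
\end{proof}

\subsection{Conclusion} \label{sec:conclusion}
We return to the shortest path for \(\delta\), and write \(v_i\) for the root of the letter on the edge \(i\). Pick \(0 \ne \eta_0 \in E\). Start after the first edge with the vector \(v_*\eta_0\), and apply the edges in turn. The letter edge \(i\) changes the current vector \(\mathbf{x}\) by \(v_i\eta_i\), where \(\eta_i = -2v_i^*\mathbf{x}\). In particular,
\[ \eta_\infty = -2\,v_*^*\,\delta\, v_*\,\eta_0. \]
We have \(\eta_i = \sum_j J_{ij}\eta_j\), where \(j\) runs through the earlier letter edges,
\[ J_{ij} = -2\, v_i^*\, G_{ij}\, v_j, \]
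and \(G_{ij}\) is the product of the labels between \(j\) and \(i\) on the path. Those labels which are incomparable with \(j\) come first and fix \(v_j\). Those which are incomparable with \(i\) come last and fix \(v_i^*\). So only the label edges \(x\) with \(j \prec x \prec i\) matter, and \(J_{ij} = 0\) unless \(j \prec i\). Let \(d\) be the number of these label edges and let \(h = h(j,i)\). We verify the hypotheses of Lemma~\ref{lem:growth}.

\smallskip
\emph{The case \(d = 0\).} Here \(J_{ij}\) is \(16N\), \(0\), or \(-2\). It is \(16N\) if \(h = 1\), by Lemma~\ref{lem:order}\,(ii).

\smallskip
\emph{The case \(d = 1\).} If the label lies in \(S^{\pm 1}\), then by Lemma~\ref{lem:presentation}\,(i), \(J_{ij}\) is a scalar which differs from \(-2(v_i,v_j)\) by at most an absolute constant.

Any other label comes from \(\Phi(e)\) for a vertex \(e\) on the variant ladder of a letter \(k\). Let \(k'\) be the rung at \(e\). The vertices of \(\Phi(e)\) have the form \(u\) or \(uk'\), where \(u\) is \(1\) or the label of a side at \(e\). So the label has the form \(uu'^{-1}\) or
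\[ uk'u'^{-1} = uu'^{-1} - 2\,v\,v'^*, \]
where \(v, v'\) are roots of variants of \(k\). The scalar element \(uu'^{-1}\) again changes \(-2(v_i,v_j)\) by at most an absolute constant. The second term adds \(4(v_i,v)(v',v_j)\). By~\eqref{eq:variant}, this lies between \(-32N\) and \(256N^2\), and it is nonnegative unless \(i\) or \(j\) carries the letter \(k\). If \(h = 1\), the latter is excluded by Lemma~\ref{lem:order}\,(ii), because \(k\) does not belong to the system of the ladder.

So for \(d \le 1\) and large \(N\), the map \(J_{ij}\) is a scalar, and (a), (b), (c) hold with an absolute constant \(C\). We now fix such an \(N\) which also satisfies Lemma~\ref{lem:growth}. This determines \(I\) and \(r_0\), independently of \(\Gamma\).

\smallskip
\emph{The case \(d \ge 2\).} The labels lie in a finite set which does not depend on \(\ell\). So \(\|J_{ij}\| \le \kappa^d\) for some \(\kappa\) independent of \(\ell\). By Lemma~\ref{lem:order}\,(i), there is a chain of at least \(\ell/A\) letter edges between any two label edges. Hence \(h \ge (d-1)\ell/A \ge d\ell/2A\). We fix an even \(\ell > 20A\) with \(2^{\ell/2A} \ge \kappa\). Then \(h > 20\) and \(\|J_{ij}\| \le 2^h\).

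If the pair is near, some letter edge is incomparable with both \(j\) and \(i\), hence with all \(d\) label edges. Its letter is then a partner letter of a piece \(m\), and all \(d\) labels lie in the kind of the type of \(m\). By~\eqref{eq:kind}, \(J_{ij}\) is a scalar. This gives (a) and (b), while (c) is vacuous.

\smallskip
Lemma~\ref{lem:growth} now shows that
\[ |v_*^*\,\delta\,v_*\,\eta_0| \ge \tfrac{N}{16}\,|\eta_0| > |\eta_0|. \]
Elements of \(\Lambda_F\) fix \(v_*\eta_0\), so \(\delta \notin \Lambda_F\). Thus \(\Delta\) intersects the infinite group \(\Lambda_F\) trivially and has infinite index in \(\Lambda\). This completes the proof of Theorem~\ref{thm:main}.

\section{Proof of Theorems~\ref{thm:solitary} and~\ref{thm:symplectic}} \label{sec:consequences}

Let \(\Delta_0 \le \Gamma_0 \le \Gamma\) be as in Theorem~\ref{thm:main}. The group \(\Delta_0\) is finitely generated and residually finite, and \(\widehat{\Delta_0} \approx \widehat{\Gamma}\). The group \(\Gamma\) is an irreducible lattice in the higher rank Lie group \(\mathbf{G}(k \otimes_\Q \R)\), which has no compact factors. By Prasad's theorem~\cite{Pra}, a discrete subgroup of this Lie group which is isomorphic to an irreducible lattice in it is itself a lattice. So \(\Delta_0 \approx \Gamma\) would make \(\Delta_0\) a lattice, and hence of finite index in \(\Gamma\). Therefore \(\Delta_0 \not\approx \Gamma\), and \(\Gamma\) is not absolutely solitary. If \(\Gamma\) is \(\SL_n(\Z)\) or \(\Sp(n;\Z)\) with \(n > r_0\), we have \(\widehat{\Delta_0} \cong \widehat{\Gamma}\) but \(\Delta_0 \not\cong \Gamma\). This proves Theorem~\ref{thm:solitary}.

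By Margulis arithmeticity, a noncocompact lattice in \(\Sp(n;\R)\), \(n \ge 2\), is commensurable with an arithmetic subgroup of a \(\Q\)-form \(\mathbf{G}\). Either \(\mathbf{G}\) is split, or it is the special unitary group of a hermitian form in \(n\) variables over an indefinite quaternion division algebra over \(\Q\) \cite[Section~2.3]{PR}. Such a form in two or more variables is isotropic, because its values form an indefinite rational quadratic form in at least eight variables. Hence \(\operatorname{rank}_\Q \mathbf{G} \ge \lfloor n/2 \rfloor\), and Theorem~\ref{thm:symplectic} follows from Theorem~\ref{thm:solitary}.

\end{document}
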